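\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Hom}{\mathrm{Hom}}
\begin{document}
\title{The Leopoldt Defect in Anticyclotomic Towers of CM Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $K$ be a CM field with maximal totally real subfield $F$, and let $\fl$ be a prime of $F$ with completion $\Q_\ell$. We study Leopoldt's conjecture at a prime $p\neq\ell$ in the tower of anticyclotomic extensions of $K$ of $\fl$-power conductor. We show that the Leopoldt defect is eventually constant, so that the conjecture holds for all but finitely many characters of the tower. The degree of $F$ is arbitrary, and $p\neq\ell$ may be any prime at least $5$ which is unramified in $K$, ordinary or not. The proof uses CM points on Shimura curves in place of transcendence theory.
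\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $L$ be a number field and $p$ a prime. The Leopoldt defect $\delta_p(L)$ is the $\Z_p$-rank of the kernel of the map from $O_L^*\otimes\Z_p$ to the pro-$p$ completion of $\prod_{v\mid p}O_{L_v}^*$. Leopoldt's conjecture predicts that $\delta_p(L)=0$. In 1967, Brumer \cite{brumer} proved it for abelian extensions of $\Q$ and of imaginary quadratic fields. For general $L$, Waldschmidt \cite{wald} showed that $\delta_p(L)$ is at most half the unit rank. Laurent \cite{laurent} and Roy \cite{roy} refined this by using the Galois action. Their results settle the conjecture for representations that occur in the units with small multiplicity, but in general they bound the defect only by a proportion of the rank.

In an infinite tower one may ask whether the defect is at least bounded. Iwasawa \cite{iwasawa} proved this for the cyclotomic $\Z_p$-extension of any number field. His argument does not apply to a $\Z_\ell$-extension with $\ell\neq p$, where the transcendence bounds grow like $\ell^n$. For class groups, the first result in such a tower was Washington's theorem on abelian fields \cite{wash}.

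Vatsal \cite{v1,v2} and Cornut \cite{cornut} found that Ratner's theorem controls special values and Heegner points in anticyclotomic towers, and Cornut and Vatsal extended this to CM fields in \cite{cv1,cv2}. In this article we use their theorem to bound the Leopoldt defect in these towers.

Let $F$ be a totally real field and $K$ a totally imaginary quadratic extension of $F$. Let $\fl$ be a prime of $F$ with $F_\fl=\Q_\ell$. Denote by $K_n$ the subfield of the ring class field of conductor $\fl^n$ over $K$ fixed by the image of the ideles of $F$, and put $K_\infty=\bigcup K_n$. The group $G=\Gal(K_\infty/K)$ is the product of a finite group and a copy of $\Z_\ell$.

\begin{theorem}\label{thmA}
Let $p\geq5$ be a prime which is different from $\ell$ and unramified in $K$. There is an integer $n_0$ such that the following statements hold for all $n\geq n_0$.
\begin{enumerate}
\item We have $\delta_p(K_n)=\delta_p(K_{n_0})$. More generally, $\delta_p(LK_n)=\delta_p(LK_{n_0})$ for every finite Galois $p$-extension $L/K$ unramified outside $p\fl$.
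\item Let $u$ be a unit of $K_n$ whose norm to $K_{n_0}$ is $1$. If $u$ is a $p$-th power in every completion of $K_n$ above $p$, then $u$ is a $p$-th power in $K_n$.
\end{enumerate}
\end{theorem}

Thus Leopoldt's conjecture holds for the $\chi$-part of the units, which has rank $[F:\Q]$ when $\chi\ne1$, for all but finitely many finite-order characters $\chi$ of $G$. Our proof does not give an effective value of $n_0$, and it says nothing about $\delta_p(K_{n_0})$. It therefore does not establish the full conjecture for any individual field.

Let $S$ be the set of places of $K$ dividing $p\fl\infty$, and let $G_{K,S}$ be the Galois group of the maximal extension of $K$ unramified outside $S$. Theorem \ref{thmA} is deduced from a statement modulo $p$.

\begin{theorem}\label{thmB}
Let $p$ be as in Theorem \ref{thmA}. Then $H^2(G_{K,S},\overline{\F}_p(\chi))=0$ for all but finitely many continuous characters $\chi:G\to\overline{\F}_p^{\,*}$.
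\end{theorem}

The closest earlier work is due to Hida. When $\fl$ and all primes of $F$ above $p$ split in $K$, his anticyclotomic main conjecture \cite{hida-mc} relates such cohomology groups to Hecke $L$-values, whose non-vanishing modulo $p$ he studied in \cite{hida-nv}. As he explains in \cite{hida-int}, that argument gives a Zariski dense set of characters rather than all but finitely many, and this does not suffice to bound the defect. Burungale, He, Tian and Ye \cite{bhty} obtained the stronger statement for self-dual Hecke characters, which are not the ones that govern Leopoldt's conjecture. We use no $L$-values and impose no splitting condition on $p$ or $\fl$.

Our substitute for elliptic units comes from a Hilbert modular form whose residual representation is the sum of the trivial character and the cyclotomic character $\omega$. Its Heegner classes lie in a stable lattice of the Galois representation, and we choose this lattice as small as the supersingular points allow. The theorem of Cornut and Vatsal then shows that the classes survive in a one-dimensional quotient of the lattice. The form is chosen so that the local conditions at $p$ force this quotient to be the trivial character, and Kolyvagin's argument gives Theorem \ref{thmB}.

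Over $\Q$, the relation between Heegner points at Eisenstein primes and elliptic units goes back to Mazur \cite{mazur}. Related uses of Eisenstein primes appear in \cite{v3} and \cite{cgls}. The idea of detecting indivisibility by supersingular reduction is that of \cite{cornut} and \cite{v2}.

\section{Notation and Hypotheses}

We write $\hat K$ and $\hat F$ for the rings of finite adeles, and a superscript $(\fl)$ indicates that the components above $\fl$ are omitted. The absolute Galois group of a field $L$ is $G_L$. We denote by $\epsilon$ the $p$-adic cyclotomic character, by $\omega$ its reduction, and by $\tilde\omega$ the Teichm\"uller lift of $\omega$. Frobenius elements are arithmetic. The following hypotheses are in force throughout.
\begin{enumerate}
\item $F$ is totally real of degree $d$, and $K/F$ is a totally imaginary quadratic extension.
\item $F_\fl=\Q_\ell$.
\item $p\geq5$, $p\neq\ell$, and $p$ is unramified in $K$.
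\end{enumerate}

For an ideal $\fc$ of $O_F$ put $O_\fc=O_F+\fc O_K$, and let $K[\fc]$ be the abelian extension of $K$ with Galois group $\hat K^*/K^*\hat F^*\hat O_\fc^*$. Thus $K_n=K[\fl^n]$. The field $K[\fc]$ is Galois over $F$, and complex conjugation acts on $\Gal(K[\fc]/K)$ by inversion. A prime of $F$ which is inert in $K$ and does not divide $\fc$ splits completely in $K[\fc]/K$.

Since $K^*/F^*$ is discrete in $\hat K^*/\hat F^*$, we have
$$G=\hat K^*/K^*\hat F^*\hat O_K^{(\fl)*},\qquad K^*\cap\hat F^*\hat O_{\fl^n}^*=F^*\quad(n\gg0).$$
Write $G=G_0\times\Gamma$ with $G_0$ finite and $\Gamma\simeq\Z_\ell$, and put $Z_n=\Gal(K_\infty/K_n)$. Then $Z_n\subset\Gamma$ for $n\gg0$. Choose $\theta$ with $O_{K,\fl}=\Z_\ell[\theta]$. For $t\in\Z_\ell$, let $\gamma_n(t)\in Z_n$ be the image of $1+\ell^nt\theta\in K_\fl^*$. For fixed $m$ and $n\gg0$, the map $t\mapsto\gamma_n(t)$ induces an isomorphism
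\begin{equation}\label{Zn}
\Z/\ell^m\Z\simeq Z_n/Z_{n+m}.
\end{equation}

The group $I=\hat K^{(\fl)*}/\hat F^{(\fl)*}\hat O_K^{(\fl)*}$ is a direct sum with one copy of $\Z$ for each prime $v\neq\fl$ of $F$ split in $K$, and one copy of $\Z/2\Z$ for each prime $v\neq\fl$ ramified in $K$. Let $G_1$ be its torsion subgroup.

\begin{lemma}\label{genus}
The map $I\to G$ is injective. In particular $I\cap G_0=G_1$, and the Frobenius of a prime of $K$ above a split prime $v\neq\fl$ has infinite order in $G$.
\end{lemma}
\begin{proof}
Suppose that $t\in\hat K^{(\fl)*}$ equals $\alpha zu$ with $\alpha\in K^*$, $z\in\hat F^*$ and $u\in\hat O_K^{(\fl)*}$. The component at $\fl$ shows that $\alpha\in K\cap F_\fl=F$. Hence $t$ is trivial in $I$.
\end{proof}

\section{An Eisenstein Congruence}

\begin{proposition}\label{form}
There exist a cuspidal automorphic representation $\Pi$ of $GL_2$ over $F$, of parallel weight two and trivial central character, and a prime above $p$ of its coefficient field $M$, such that the associated Galois representation $V$ of determinant $\epsilon$ has the following properties.
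\begin{enumerate}
\item The semisimplified reduction of $V$ is $1\oplus\omega$.
\item For each $\fp\mid p$, the representation $\Pi_\fp$ is a principal series, and $V|_{G_{F_\fp}}$ has a one-dimensional quotient $V^-$ on which inertia acts by $\tilde\omega$.
\item If $d$ is even, there is a prime $\fr_0\nmid p\ell$, inert in $K$, with $(\Nm\fr_0)^2\not\equiv1\bmod p$, at which $\Pi$ is an unramified twist of the Steinberg representation.
\item Every other prime at which $\Pi$ ramifies is prime to $\ell$ and splits in $K$.
\end{enumerate}
\end{proposition}
\begin{proof}
We start over $\Q$ with a standard construction (compare \cite{bm}). Choose a prime $N\neq\ell$ which splits completely in $K$ and satisfies $N\equiv1\bmod p^2$. Put $w=p-1\geq4$, and let $E_w$ be the Eisenstein series of level one and weight $w$ with constant term $-B_w/2w$. The form $E_w(z)-E_w(Nz)$ on $\Gamma_0(N)$ has integral coefficients, and its first coefficient is $1$. Its constant terms at the two cusps are $0$ and $-\frac{B_w}{2w}(1-N^{-w})$. The latter is divisible by $p$, because $pB_w$ is $p$-integral.

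The reduction of this form is therefore a cusp form modulo $p$. Since $p\geq5$, it is the reduction of a cusp form on $\Gamma_0(N)$. The Deligne--Serre lemma gives a cuspidal eigenform of weight $w$ with $a_q\equiv1+q^{w-1}$ for all primes $q\neq N$, including $q=p$. This eigenform is ordinary. By Hida theory \cite{hida86}, it is congruent to an ordinary newform $g$ of weight two, character $\tilde\omega^{-2}$ and level $p$ or $pN$. The representation $\rho_g$ has determinant $\epsilon\tilde\omega^{-2}$ and residual semisimplification $1\oplus\omega^{-1}$.

By a theorem of Dieulefait \cite{dieu}, every classical newform of weight at least two has a base change to every totally real field. Let $g_F$ be the base change of $g$, and let $\fn$ be its level. The character $\tilde\omega^{-2}$ is ramified at each $\fp\mid p$. So $\fp$ divides $\fn$ exactly once, and $g_F$ is an ordinary principal series at $\fp$. The local Galois representation of an ordinary form has an unramified quotient \cite[Theorem 2]{wiles}. If $d$ is odd, we may thus take $\Pi=g_F\otimes\tilde\omega$.

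Suppose that $d$ is even. We use Taylor's level raising theorem \cite[Theorem 1]{taylor}, which has no hypothesis on the residual representation. It provides a constant $c_0$ with the following property. If $\fr\nmid\fn p$ is a prime such that
$$\mathrm{ord}_p\big(a_\fr(g_F)^2-\tilde\omega^{-2}(\fr)(\Nm\fr+1)^2\big)>c_0+\mathrm{ord}_p(\Nm\fr+1),$$
then there is an eigenform $g'$ of parallel weight two and level $U_1(\fn)\cap U_0(\fr)$, new at $\fr$, whose character and whose Hecke eigenvalues at all primes other than $\fr$ are congruent to those of $g_F$.

The fields $K$ and $F(\mu_p)$ are linearly disjoint over $F$. Choose $\sigma_0\in G_F$ which is nontrivial on $K$ and for which $\omega(\sigma_0)$ generates $\F_p^*$. Let $\sigma$ be a limit point of the sequence $\sigma_0^{p^j}$. Then $\sigma$ is nontrivial on $K$, we have $\epsilon(\sigma)=\tilde\omega(\sigma_0)$, and $\rho_g(\sigma)$ has eigenvalues $1$ and $\tilde\omega(\sigma_0)^{-1}$. Hence
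$$(\mathrm{tr}\,\rho_g(\sigma))^2=\tilde\omega(\sigma)^{-2}(\epsilon(\sigma)+1)^2,$$
and $\epsilon(\sigma)+1$ is a unit. Taylor's theorem therefore applies to any prime $\fr_0\nmid pN\ell$ whose Frobenius is close enough to $\sigma$. Such a prime is inert in $K$, and $\Nm\fr_0$ is a primitive root modulo $p$.

The character of $g'$ is $\tilde\omega^{-2}\xi^2$, where $\xi$ has $p$-power order and conductor dividing $\fn$. In particular $\xi$ is unramified outside $N$. As before, $g'$ is an ordinary principal series at each $\fp\mid p$. We take $\Pi=g'\otimes\tilde\omega\xi^{-1}$.
\end{proof}

Fix a finite extension $E$ of the chosen completion of $M$ which contains the roots of unity of order $\ell^2|G_0|$. Let $\cO$ be its ring of integers, $\lambda$ the maximal ideal and $k$ the residue field. We extend scalars of $V$ to $E$. Let $\ell^m$ be the exact power of $\ell$ dividing $|k^*|$, so that $m\geq2$.

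We identify characters $G\to\overline\F_p^{\,*}$ with their Teichm\"uller lifts. Suppose that such a character $\chi$ is trivial on $Z_{n+m}$ but not on $Z_{n+m-1}$, with $n\gg0$. By (\ref{Zn}), the function $\psi(t)=\chi(\gamma_n(t))$ is a faithful character of $\Z/\ell^m\Z$. We call the pair $(\chi|_{G_0},\psi)$ the \emph{type} of $\chi$.

There are finitely many types, and finitely many characters for each $n$. We therefore fix a type $(\chi_0,\psi)$ until the end of Section 6, and $\chi$ will denote a character of this type, with $n$ as above. Put $\zeta=\psi(1)$. Note that $\zeta^2-1$ is a unit of $\cO$.

\section{CM Points and a Test Vector}

Let $B$ be a quaternion algebra over $F$ ramified at all real places but one, at $\fr_0$ if $d$ is even, and nowhere else. Fix an embedding $K\hookrightarrow B$. For a subgroup $U\subset\hat B^*$ which is the product of $\hat F^*$ and a compact open subgroup, let $X_U$ be the Shimura curve with complex points
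$$B^*\backslash(\mathbb{C}-\mathbb{R})\times\hat B^*/U,$$
compactified if $F=\Q$. It is a smooth projective curve over $F$, and $G_F$ permutes its geometric components transitively. Let $J_U$ be its Jacobian.

By the Jacquet--Langlands correspondence and the Eichler--Shimura construction \cite[\S3.2]{yzz}, there is an abelian variety $A/F$ with an action of $O_M$ such that
$$\pi=\varinjlim_U\Hom_F(J_U,A)\otimes\Q$$
is a model over $M$ of the finite part of the transfer of $\Pi$ to $B^*$. It has good reduction wherever $\Pi$ is unramified, in particular at $\fl$. The module $T=T_pA\otimes_{O_M\otimes\Z_p}\cO$ is a $G_F$-stable lattice in $V$.

We identify $B_\fl$ with $M_2(\Q_\ell)$ in such a way that $\theta$ is given by the first matrix below, and we put
$$\theta=\begin{pmatrix}\mathrm{Tr}\,\theta&1\\-\Nm\theta&0\end{pmatrix},\qquad g_n=\begin{pmatrix}\ell^n&0\\0&1\end{pmatrix},\qquad u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix}.$$

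\begin{lemma}
There is a non-zero vector $\phi\in\pi\otimes_ME$ which is fixed by $\hat O_K^{(\fl)*}$, on which $G_1$ acts by $\chi_0$, and which satisfies $u(t)\phi=\psi(t)\phi$ for all $t\in\Z_\ell$.
\end{lemma}
\begin{proof}
The conditions are linear, so we may pass to an algebraically closed field and work one place at a time. At almost all places we take the spherical vector. At a split place $v\neq\fl$, a translate of the newvector is fixed by $O_{K_v}^*$. At a non-split place $v\neq\fl,\fr_0$, the representation $\pi_v$ is a principal series with trivial central character. Its restriction to $K_v^*$ is $C^\infty(K_v^*/F_v^*)$, which contains every character of $K_v^*/F_v^*$. At $\fr_0$ the representation is an unramified character of the reduced norm.

At $\fl$ we use the Kirillov model for an additive character $e$. Take the characteristic function of the set of $x\in\Q_\ell$ such that $e(tx)=\psi(t)$ for all $t\in\Z_\ell$. This is a compact open subset of $\Q_\ell^*$, since $\psi\neq1$.
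\end{proof}

Choose a level $U=\prod U_v$ which fixes $\phi$, contains $\hat F^*\hat O_K^{(\fl)*}$, and is normalized by $K_v^*$ for the ramified primes $v\neq\fl$. We take $U_\fl$ to be the product of $\Q_\ell^*$ and a principal congruence subgroup. Write $X=X_U$.

A suitable multiple of the Hodge class defines a morphism $X\to J_U$ over $F$ which commutes with the Hecke action (see \cite[\S3.1]{yzz} and \cite[\S1]{nek}). After scaling, we may assume that $\phi\in\Hom_F(J_U,A)\otimes_{O_M}\cO$. We then regard $\phi$ as a $G_F$-equivariant map
$$\phi:X(\overline F)\to A(\overline F)\otimes_{O_M}\cO.$$

Let $z_0$ be a fixed point of $K^*$ in $\mathbb{C}-\mathbb{R}$. The CM points $[z_0,b]$ are defined over the maximal abelian extension of $K$. We normalize the reciprocity map so that $t\in\hat K^*$ sends $[z_0,b]$ to $[z_0,tb]$. Put $x_n=[z_0,g_n]\in X(K_\infty)$. These points are distinct, since the conductor of $x_n$ at $\fl$ is $\fl^n$. As in \cite[\S5]{hamieh}, we have
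$$g_n^{-1}(1+\ell^nt\theta)g_n=\begin{pmatrix}1+\ell^nt\,\mathrm{Tr}\,\theta&t\\-\ell^{2n}t\,\Nm\theta&1\end{pmatrix}\in u(t)U_\fl\qquad(t\in\Z_\ell,\ n\gg0).$$
It follows that
\begin{equation}\label{equiv}
\sigma\phi(x_n)=\chi(\sigma)\phi(x_n)\qquad\text{for }\sigma\in G_1Z_n.
\end{equation}

Let $\mathcal R$ be the set of primes of $F$ which are inert in $K$, are prime to $p\ell$ and to the discriminant of $B$, and at which $U$ is maximal. For $\fq\in\mathcal R$, let $h_\fq$ be an element of the corresponding maximal order of $B_\fq$ whose reduced norm is a uniformizer. Put $x_{n,\fq}=[z_0,g_nh_\fq]$, and also $x_{n,1}=x_n$. For $\fq\in\mathcal R\cup\{1\}$ we write
$$H_\fq=K[\fl^{n+m}\fq],\qquad P_\fq=\phi(x_{n,\fq})\in A(H_\fq)\otimes_{O_M}\cO.$$

Choose $\iota\in G_K$ to be a product of inertia elements above $\fl$ which corresponds to $1+\ell^n\theta$ under the reciprocity map. Then $\iota$ acts trivially on every Galois extension of $F$ unramified at $\fl$, and it has order $\ell^m$ on $H_\fq$. Moreover,
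\begin{equation}\label{iota}
\chi(\iota)=\zeta,\qquad \iota x_{n,\fq}=x_{n,\fq}\cdot u(1),\qquad \iota P_\fq=\zeta P_\fq.
\end{equation}
Since $u(1)$ has reduced norm $1$, the points $x_{n,\fq}$ and $\iota x_{n,\fq}$ lie on the same geometric component. The lower bound on $n$ needed for these statements does not depend on $\fq$.

Finally, we recall the Euler system relations \cite[\S4]{nek}. For $\fq\in\mathcal R$, the extension $H_\fq/H_1$ is cyclic of degree $\Nm\fq+1$ and totally ramified above $\fq$. If $a_\fq$ is the Hecke eigenvalue of $\Pi$, then
\begin{equation}\label{euler}
\mathrm{Tr}_{H_\fq/H_1}P_\fq=a_\fq P_1,\qquad \red(\sigma P_\fq)=\Fr_\fq\,\red(\sigma P_1)\quad(\sigma\in G_K),
\end{equation}
where $\red$ denotes reduction at a fixed place of $\overline F$ above $\fq$.

\section{Distribution of CM Points Modulo Inert Primes}

For $\fr\in\mathcal R$, the curve $X$ has good reduction at $\fr$, and we identify the geometric components of its two fibres. Fix a place of $\overline F$ above $\fr$, and let $k_\fr$ be the residue field of $K$ at $\fr$. For $\fq\neq\fr$, all $G_K$-conjugates of $x_{n,\fq}$ reduce to supersingular points of $X(k_\fr)$; see \cite[\S3]{cv1}.

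Let $\mathcal T$ be a set of representatives for $G_0/G_1$ containing $1$. We need the following case of the theorem of Cornut and Vatsal.

\begin{theorem}[{\cite[Theorem 3.5]{cv1}}]\label{cv}
Fix $\fr\in\mathcal R$. The following holds for all $n\gg0$. Let $\sigma_0\in G$, and for each $\tau\in\mathcal T$ let $s_\tau$ be a supersingular point on the component of $\tau\sigma_0x_n$. Then there is $\sigma\in G$ such that $\red(\tau\sigma x_n)=s_\tau$ for all $\tau\in\mathcal T$.
\end{theorem}

The theorem in \cite{cv1} concerns all but finitely many CM points of an $\fl$-isogeny class, at an arbitrary compact level which is maximal at $\fr$. It passes to our quotient by $\hat F^*$. Its hypothesis is that no ratio of two distinct elements of $\mathcal T$ comes from an idele whose $\fl$-component lies in $K^*F_\fl^*$. Such a ratio would belong to $I\cap G_0$, so the hypothesis holds by Lemma \ref{genus}.

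We also need to know that inert primes detect cohomology classes. Let $\cO[\chi]$ be the unramified extension of $\cO$ generated by the values of $\chi$. For an $\cO[G_K]$-module $W$, write $W(\chi^{\pm1})$ for $W\otimes_\cO\cO[\chi]$ with the action twisted by $\chi^{\pm1}$. A superscript $\zeta^{\pm1}$ denotes an eigenspace of $\iota$. Taking such eigenspaces is exact on $\Gal(H_\fq/K)$-modules, because $\ell\neq p$. Fix a complex conjugation $c\in G_F$.

\begin{lemma}\label{cheb}
Let $H=H_\fq$ with $\fq\in\mathcal R\cup\{1\}$. Let $F'/F$ be a finite Galois extension unramified at $\fl$, and let $W$ be a finite $\cO[\Gal(F'/F)]$-module.
\begin{enumerate}
\item We have $H^0(H,W)^{\zeta^{\pm1}}=0$, and restriction embeds $H^1(K,W(\chi^{\mp1}))$ into $H^1(H,W\otimes\cO[\chi])^{\zeta^{\pm1}}$.
\item If $y\in H^1(H,W)^{\zeta^{\pm1}}$ is non-zero, then $\sigma\mapsto y((c\sigma)^2)$ is a non-zero homomorphism $G_{HF'}\to W$.
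\end{enumerate}
\end{lemma}
\begin{proof}
The element $\iota$ acts trivially on $W$, which gives the first assertion. It is central in $\Gal(H/K)$ and acts on $W(\chi^{\mp1})$ by $\zeta^{\mp1}$. So $H^1(\Gal(H/K),W(\chi^{\mp1})^{G_H})=0$, which gives the second.

For (2), put $H'=HF'$. The image of $\iota$ is central in $\Gal(H'/K)$, and conjugation by $c$ inverts it. Hence $\iota$ acts trivially on $H^1(\Gal(H'/H),W)$, and $y$ restricts to a non-zero homomorphism on $G_{H'}$. For $\sigma\in G_{H'}$ we have
$$y((c\sigma)^2)=y(c\sigma c)+y(\sigma).$$
Replacing $\sigma$ by $\iota^{-1}\sigma\iota$ multiplies one term on the right by $\zeta$ and the other by $\zeta^{-1}$. Since $\zeta-\zeta^{-1}$ is a unit, the sum cannot vanish identically.
\end{proof}

Suppose that $y((c\sigma)^2)\neq0$. By Chebotarev's theorem, there are infinitely many $\fr\in\mathcal R$ with a Frobenius element $\Fr_\fr$ arbitrarily close to $c\sigma$. At the corresponding place, the decomposition group in $G_K$ acts trivially on $W$, and $y(\Fr_\fr^2)\neq0$. Thus $y$ is locally non-trivial there.

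\section{The $\lambda$-adic Divisibility of Heegner Classes}

Write $\partial$ for the Kummer map. For $\fr\in\mathcal R$ and $s\in X(k_\fr)$, we have a class
$$\partial\phi(s)\in H^1(k_\fr,T)=T/(\Fr_\fr^2-1)T.$$

\begin{definition}
A $G_F$-stable lattice $T'\subset T$ is \emph{admissible} if, for every $\fr\in\mathcal R$ and every pair of supersingular points $s,s'\in X(k_\fr)$ on the same geometric component, the classes $\partial\phi(s)$ and $\partial\phi(s')$ have the same image in $H^1(k_\fr,T/T')$.
\end{definition}

This notion depends only on the type of $\chi$. The lattice $T$ is admissible, and so is every stable sublattice of $T$ containing an admissible one.

\begin{lemma}\label{divisible}
Let $T'$ be admissible, and let $\fq\in\mathcal R\cup\{1\}$. Then $\partial P_\fq$ is the image of a unique class in $H^1(H_\fq,T')^\zeta$.
\end{lemma}
\begin{proof}
For every $\sigma\in G_K$, formula (\ref{iota}) gives
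$$(\zeta-1)\sigma P_\fq=\phi(\sigma\iota x_{n,\fq})-\phi(\sigma x_{n,\fq}),$$
and the two CM points on the right lie on the same component. So the image of $\partial P_\fq$ in $H^1(H_\fq,T/T')^\zeta$ is trivial at every place above every $\fr\in\mathcal R-\{\fq\}$. By Lemma \ref{cheb}, this image is zero. Uniqueness follows from $H^0(H_\fq,T/T')^\zeta=0$.
\end{proof}

\begin{lemma}
There are only finitely many admissible lattices.
\end{lemma}
\begin{proof}
Since $\Pi$ is cuspidal, $V$ is irreducible and has finitely many homothety classes of stable lattices. It therefore suffices to show that $p^jT$ is not admissible for some $j$.

Suppose otherwise. Lemma \ref{divisible} and the Mordell--Weil theorem give $\phi(x_n)=0$ for all $n\gg0$. Write $\phi=\sum\phi_i\otimes e_i$, where the $e_i\in E$ are linearly independent over $M$ and the $\phi_i:J_U\to A$ are non-zero homomorphisms. Then $\phi_1(x_n)$ is a torsion point of $A(K_\infty)$.

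The torsion subgroup of $A(K_\infty)$ is finite, because $K_\infty$ embeds in $K_\fr$ for $\fr\in\mathcal R$. As $\phi_1$ is defined over $F$, it is non-constant on every geometric component of $X$. So the $x_n$ lie in a finite set, which is a contradiction.
\end{proof}

We now fix a minimal admissible lattice $T_0$ and a maximal proper $G_F$-stable sublattice $T_1\subset T_0$. The quotient
$$C=T_0/T_1$$
is isomorphic to $k$ or to $k(\omega)$. Fix $\nu$ with $p^\nu T\subset T_1$.

Let $\mathcal A=(A(\overline F)\otimes_{O_M}\cO)(\chi^{-1})$. This $G_K$-module is $p$-divisible, and $\mathcal A[p^\nu]=(T/p^\nu T)(\chi^{-1})$. It contains the invariant element
$$P_\chi=\sum_{\sigma\in\Gal(H_1/K)}\chi^{-1}(\sigma)\,\sigma P_1.$$
By Lemmas \ref{cheb} and \ref{divisible}, the Kummer class of $P_\chi$ in $H^1(K,\mathcal A[p^\nu])$ comes from a unique class in $H^1(K,(T_0/p^\nu T)(\chi^{-1}))$. Let
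$$y_\chi\in H^1(K,C(\chi^{-1}))$$
be the image of the latter.

\begin{proposition}\label{nonzero}
For $n\gg0$ we have $y_\chi\neq0$.
\end{proposition}
\begin{proof}
Since $T_1$ is not admissible, there are $\fr\in\mathcal R$ and supersingular points $s,s'\in X(k_\fr)$ on one component whose classes differ in $W=H^1(k_\fr,T/T_1)$. These are independent of $\chi$. For $\sigma\in G$, let $h(\sigma)\in W$ be the image of $\partial\phi(\red(\sigma x_n))$, and put
$$b(\sigma)=\sum_{\tau\in\mathcal T}\chi_0^{-1}(\tau)h(\tau\sigma).$$
By (\ref{equiv}), we have $b(g\sigma)=\chi(g)b(\sigma)$ for $g\in G_0Z_n$.

Assume that $y_\chi=0$. Then the Kummer class of $P_\chi$ vanishes in $H^1(K,(T/T_1)(\chi^{-1}))$. Let $\gamma$ generate $\Gam$, and write $[\Gamma:Z_n]=\ell^j$. Localizing at $\fr$, we obtain
\begin{equation}\label{sum}
|G_1|\,\ell^m\sum_{a=0}^{\ell^j-1}\chi^{-1}(\gamma)^a\,b(\gamma^a)=0\qquad\text{in }W\otimes_\cO\cO[\chi].
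\end{equation}

The next step is the trace argument of Washington and Vatsal \cite{wash,v2}, used over totally real fields in \cite[\S5]{hamieh}. The root of unity $\chi(\gamma)$ has order $\ell^{m+j}$. Since $\ell^m$ exactly divides $|k^*|$ and $m\geq2$, it has degree $\ell^j$ over $k$. Its powers in (\ref{sum}) thus form a basis of $\cO[\chi]$ over $\cO$. As $|G_1|\ell^m$ is prime to $p$, each $b(\gamma^a)$ is zero. Hence $b$ vanishes on all of $G$.

The pair $\Fr_\fr s,\Fr_\fr s'$ also has distinct classes in $W$, because $\phi$ is defined over $F$ and $T_1$ is $G_F$-stable. Now $G_F=G_K\cup\Fr_\fr^{-1}G_K$ acts transitively on the components. Replacing the pair by its Frobenius translate if necessary, we may assume that $s$ and $s'$ lie on the component of $\sigma_0x_n$ for some $\sigma_0\in G$.

For $n\gg0$, Theorem \ref{cv} gives $\sigma,\sigma'\in G$ with $\red(\sigma x_n)=s$, $\red(\sigma'x_n)=s'$ and
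$$\red(\tau\sigma x_n)=\red(\tau\sigma'x_n)=\red(\tau\sigma_0x_n)\qquad(\tau\in\mathcal T,\ \tau\neq1).$$
Then $b(\sigma)-b(\sigma')$ is the image of $\partial\phi(s)-\partial\phi(s')$ in $W$, which is non-zero. This is a contradiction.
\end{proof}

\section{A Kolyvagin Descent}

Put $F'=F(A[p^\nu],\mu_{p^\nu})$, which is unramified at $\fl$. The next lemma adapts Kolyvagin's construction, as presented in \cite[\S\S4--6]{gross}, to the subquotient $C$.

\begin{lemma}\label{koly}
Let $\fq\in\mathcal R$ be a prime such that $\Fr_\fq$ acts on $F'$ as a complex conjugation. There is a class $\kappa\in H^1(K,C(\chi^{-1}))$ with the following properties.
\begin{enumerate}
\item It is unramified outside $\fq$, $S$ and the primes where $\Pi$ ramifies.
\item If $y_\chi$ is locally non-trivial at $\fq$, then $\kappa$ is ramified at $\fq$.
\item If $C\simeq k(\omega)$, then $\kappa$ is locally trivial at every prime above $p$.
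\end{enumerate}
\end{lemma}
\begin{proof}
Both $a_\fq$ and $\Nm\fq+1$ lie in $p^\nu\cO$. Let $\sigma_\fq$ generate $\Gal(H_\fq/H_1)$, and put $D_\fq=\sum_{i=0}^{\Nm\fq}i\sigma_\fq^i$. Choose a set $\mathcal S\subset\Gal(H_\fq/K)$ of representatives for $\Gal(H_1/K)$, and put
$$Q=\sum_{\sigma\in\mathcal S}\chi^{-1}(\sigma)\,\sigma P_\fq.$$
This element belongs to $\mathcal A_\fq=(A(H_\fq)\otimes_{O_M}\cO[\chi])^\zeta$, which we view as a submodule of $\mathcal A$. The module $\mathcal A_\fq$ is torsion-free, since $\iota$ fixes $A[p^\infty]$. The trace relation in (\ref{euler}) gives
\begin{equation}\label{deriv}
(\sigma_\fq-1)D_\fq Q=(\Nm\fq+1)Q-a_\fq P_\chi.
\end{equation}
The same relation shows that $D_\fq P_\fq$ is $\sigma_\fq$-invariant modulo $p^\nu\mathcal A_\fq$. Hence $D_\fq Q$ is invariant modulo $p^\nu\mathcal A_\fq$ under the twisted action of $G_K$.

Choose $R\in\mathcal A$ with $p^\nu R=D_\fq Q$. We obtain a cocycle with values in $\mathcal A[p^\nu]$ by setting
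$$\tilde\kappa(g)=(g-1)R-\frac{(g-1)D_\fq Q}{p^\nu},$$
where the division takes place in $\mathcal A_\fq$. Its restriction to $G_{H_\fq}$ is the Kummer cocycle of $D_\fq Q$.

By Lemma \ref{divisible}, $\partial(D_\fq Q)$ comes from a class $z\in H^1(H_\fq,T_0\otimes\cO[\chi])^\zeta$. By Lemma \ref{cheb}(1), the class of $\tilde\kappa$ therefore comes from a unique class in $H^1(K,(T_0/p^\nu T)(\chi^{-1}))$. Define $\kappa$ to be its image in $H^1(K,C(\chi^{-1}))$. The restriction of $\kappa$ to $H_\fq$ is the reduction of $z$, again by Lemma \ref{cheb}(1).

At a prime not excluded in (1), the inertia group lies in $G_{H_\fq}$ and $A$ has good reduction. So $\tilde\kappa$ vanishes on inertia, which proves (1).

For (2), note that $G_{K_\fq}$ acts trivially on $\mathcal A[p^\nu]$. The values of a cocycle on this group thus depend only on its class. Lift $\sigma_\fq$ to an element of inertia. By (\ref{deriv}) and the congruence in (\ref{euler}),
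$$\red\,\tilde\kappa(\sigma_\fq)=\Big(\frac{a_\fq}{p^\nu}-\frac{\Nm\fq+1}{p^\nu}\,\Fr_\fq\Big)\red\,P_\chi.$$
Let $\tilde y$ be the Kummer cocycle of $P_\chi$, and choose $R'$ with $p^\nu R'=\red\,P_\chi$. The relation $\Fr_\fq^2-a_\fq\Fr_\fq+\Nm\fq=0$ gives
$$\red\,\tilde y(\Fr_\fq^2)=(\Fr_\fq^2-1)R'=\Big(\frac{a_\fq}{p^\nu}\,\Fr_\fq-\frac{\Nm\fq+1}{p^\nu}\Big)\red\,P_\chi.$$
Since $\Fr_\fq^2$ fixes $\red\,P_\chi$, and reduction is injective on $p^\nu$-torsion, we conclude that
$$\tilde\kappa(\sigma_\fq)=\Fr_\fq\,\tilde y(\Fr_\fq^2).$$
Both sides lie in $(T_0/p^\nu T)\otimes\cO[\chi]$, and $\Fr_\fq$ preserves $T_1$. This proves (2).

For (3), let $L$ be a completion of $H_\fq$ above $p$. It is unramified over $\Q_p$, so $\omega$ is non-trivial on its inertia group. Let $T_0^-$ be the image of $T_0$ in $V^-$. Kummer classes lie in $H^1_f(L,V)$ by \cite[Example 3.11]{bk}. Since $V^-$ is a non-trivial potentially unramified character, $H^1_f(L,V^-)=0$ by \cite[Corollary 3.8.4]{bk}. Also $H^1(L,T_0^-)$ is torsion-free, because $H^0(L,V^-/T_0^-)=0$. Hence $z$ has trivial image in $H^1(L,T_0^-\otimes\cO[\chi])$.

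Inertia acts on the kernel of $T_0\to T_0^-$ by $\epsilon\tilde\omega^{-1}$, which is trivial modulo $\lambda$. If $C\simeq k(\omega)$, the map $T_0\to C$ must therefore factor through $T_0^-$. So $\kappa$ vanishes over $L$. As $H^0(L,C)=0$, inflation--restriction shows that it already vanishes over the completion of $K$.
\end{proof}

Let $k_\chi$ be the residue field of $\cO[\chi]$, and let $D=\Hom_k(C,k(\omega))(\chi)$ be the Tate dual of $C(\chi^{-1})$. Let $\Sigma$ be the set of primes of $K$ not dividing $p$ at which $\Pi$ ramifies.

\begin{proposition}\label{kill}
Let $n\gg0$, and let $\beta\in H^1(G_{K,S},D)$ be locally trivial at the primes of $\Sigma$. Assume either that $\beta$ is locally trivial above $p$, or that $C\simeq k(\omega)$. Then $\beta=0$.
\end{proposition}
\begin{proof}
Suppose that $\beta\neq0$. By Proposition \ref{nonzero} and Lemma \ref{cheb}, the maps
$$\sigma\mapsto\beta((c\sigma)^2),\qquad\sigma\mapsto y_\chi((c\sigma)^2)$$
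are non-zero homomorphisms on $G_{H_1F'}$. A group is not the union of two proper subgroups, so some $\sigma$ lies in neither kernel. Choose $\fq\in\mathcal R$ with Frobenius sufficiently close to $c\sigma$. Then $\beta$ and $y_\chi$ are both locally non-trivial at $\fq$, and Lemma \ref{koly} provides a class $\kappa$ ramified at $\fq$.

Consider the local Tate pairings of $\kappa$ with $\beta$. At $\fq$ the pairing is non-zero, since $\beta$ spans the unramified line and the unramified subspaces are exact annihilators. Above $p$ and at $\Sigma$, one of the two classes is trivial. At a prime $v$ above $\fl$, the characters $D$ and $C(\chi^{-1})$ are both ramified. So $H^1(K_v,D)=0$ by local duality and the local Euler characteristic formula. At every other finite prime, both classes are unramified.

The sum of the local pairings is thus non-zero, contrary to global reciprocity.
\end{proof}

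We can now identify $C$ and complete the argument.

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $v\in\Sigma$ lie above a prime which splits in $K$. By Lemma \ref{genus}, the $(p-1)$-st power of its Frobenius generates an open subgroup of $G$, and this subgroup contains $Z_n$ for $n\gg0$. Hence Frobenius acts non-trivially on $D$, and every class unramified at $v$ is locally trivial at $v$. The only other possible member of $\Sigma$ is the prime above $\fr_0$.

Suppose that $C\simeq k(\omega)$. The global Euler characteristic formula gives
$$\dim_{k_\chi}H^1(G_{K,S},D)\geq d.$$
Local triviality at $\fr_0$ is at most one linear condition, and it is present only when $d$ is even. So there is a non-zero class which is locally trivial on $\Sigma$. This contradicts Proposition \ref{kill}.

Therefore $C\simeq k$ and $D\simeq k_\chi(\omega\chi)$. If $d$ is even, the Frobenius of $K$ at $\fr_0$ acts on $D$ by $(\Nm\fr_0)^2\neq1$. So for every $d$, each class in $H^1(G_{K,S},D)$ is locally trivial on $\Sigma$. Proposition \ref{kill} now shows that
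$$H^1(G_{K,S},D)\to\bigoplus_{v\in S}H^1(K_v,D)$$
is injective. By Poitou--Tate duality \cite[Theorem 8.6.7]{nsw}, the group $H^2(G_{K,S},k_\chi(\chi^{-1}))$ injects into $\bigoplus_{v\in S}H^2(K_v,k_\chi(\chi^{-1}))$.

For finite $v\in S$, the summand is dual to $H^0(K_v,D)$. This is zero because $D$ is ramified at $v$. The infinite places are complex. Hence $H^2(G_{K,S},k_\chi(\chi^{-1}))=0$ for all but finitely many $\chi$ of the given type. There are finitely many types, and the theorem follows.
\end{proof}

\section{Stabilization of the Leopoldt Defect}

Choose $n_0\geq1$ such that every exceptional character in Theorem \ref{thmB} is trivial on $Z_{n_0}$. The group $Z_{n_0}$ is pro-$\ell$.

\begin{proposition}\label{stable}
Let $L/K$ be a finite Galois $p$-extension unramified outside $S$. For $n\geq n_0$, corestriction is an isomorphism
$$H^2(G_{LK_n,S},\Z_p)\simeq H^2(G_{LK_{n_0},S},\Z_p).$$
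\end{proposition}
\begin{proof}
Put $\mathcal G=\Gal(LK_n/K)$. The subgroup $\Gal(LK_n/LK_{n_0})$ is central, and it is isomorphic to the $\ell$-group $Z_{n_0}/Z_n$. Its averaging idempotent gives a decomposition
$$\Z_p[\mathcal G]=\Z_p[\Gal(LK_{n_0}/K)]\oplus Y.$$
The kernel of $\mathcal G\to\Gal(K_n/K)$ is a normal $p$-subgroup. So the composition factors of $Y\otimes\overline\F_p$ are characters of $G$, and they are non-trivial on $Z_{n_0}$.

Theorem \ref{thmB} and d\'evissage give $H^2(G_{K,S},Y/pY)=0$. Nakayama's lemma then gives $H^2(G_{K,S},Y)=0$. The assertion follows from Shapiro's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $L'$ be a finite extension of $K$ unramified outside $S$, with $r_2$ complex places. By class field theory, $H^1(G_{L',S},\Z_p)$ has rank $r_2+1+\delta_p(L')$. The Euler characteristic formula then shows that $H^2(G_{L',S},\Z_p)$ has rank $\delta_p(L')$. Part (1) follows from Proposition \ref{stable}.

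For (2), take $L=K$ and put $\overline Y=Y/pY$. By the norm condition and Shapiro's lemma, the Kummer class of $u$ belongs to $H^1(G_{K,S},\overline Y\otimes\mu_p)$. It is locally trivial above $p$ by assumption. It is locally trivial above $\fl$ because every composition factor of $\overline Y\otimes\overline\F_p$ is ramified there, so that the local cohomology vanishes.

By Poitou--Tate duality, the group of classes which are locally trivial on $S$ is dual to a subgroup of $H^2(G_{K,S},\Hom(\overline Y,\F_p))$. This last group is zero, since $\overline Y$ is self-dual. Hence $u$ is a $p$-th power in $K_n$.
\end{proof}

\end{document}
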